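\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,amscd}
\usepackage{hyperref}

\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\g{\gamma}
\def\Om{\Omega}
\def\Ad{{\rm Ad}\,}
\def\Dom{{\rm Dom}}
\def\supp{{\rm supp}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{\Huge{Energy and information on a null plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the vacuum modular Hamiltonian of the region bounded by any bounded continuous cut of a null plane, in a general Quantum Field Theory with the Bisognano-Wichmann property. If the local time-slice axiom holds, it is the boost generator minus the integral of the cut against a commutative, positive operator valued measure, the null energy flux. This holds in every spacetime dimension $\geq3$ and needs no stress-energy tensor. Haag duality and the Markov property for the cuts are consequences. In dimensions three and four, a stress-energy tensor of canonical dimension leads to the same conclusion, and the flux is its integral along the light rays. Finally, we show that the local QNEC is saturated in all normal states of finite relative entropy if and only if the flux has no atoms.
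\end{abstract}

\newpage

\section{Introduction}
Ciolli, Longo and Ruzzi \cite{CLR} computed the relative entropy, on a wedge, between a coherent state of the free scalar field and the vacuum. When the wedge slides along its horizon, the second derivative of this entropy is $2\pi$ times the integral over the edge of the null energy density of the wave. This is an instance of the Quantum Null Energy Condition (QNEC) \cite{BFKLW}.

Convexity of the relative entropy is now known for general half-sided modular inclusions \cite{CF,HL,F}. These theorems involve a single abstract positive operator, the generator of the inclusion, and they leave three questions aside. How are the generators of different deformations of the edge related? Are they given by the energy density? When is the QNEC an equality? We study these questions for general, possibly interacting, theories on Minkowski spacetime $\R^{d+1}$, $d\geq 2$.

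Write $u=x^0-x^1$, $v=x^0+x^1$, and let $y\in\R^{d-1}$ denote the remaining coordinates. A function $\g(y)$ defines the cut $v=\g(y)$ of the null plane $u=0$. Let $\M_\g$ be the von Neumann algebra of the region $W_\g$ to the right of the cut, and $\Delta_\g=e^{-2\pi K_\g}$ its vacuum modular operator. For $\g=0$ the region is a wedge and $K_0=K$ is the boost generator \cite{BW}. Our results come in three steps.
\smallskip

\noindent
{\it The modular Hamiltonian of a cut.} We prove that the local time-slice axiom implies
\begin{equation}\label{intro1}
K_\g=K-\int\g(y)\,d\E(y)
\end{equation}
for all bounded continuous $\g$ (Theorem \ref{TS}, Corollary \ref{structure}). Here $\E$ is a measure whose values are commuting positive operators, and whose total mass is the null momentum. We call it the {\it null energy flux}. The modular group of every cut moves all the other cuts geometrically, Haag duality holds for every $W_\g$, and the vacuum has the Markov property. The theorem also covers free massless fields of integer helicity larger than one, which have no stress-energy tensor.

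This structure was put forward by Casini, Test\'e and Torroba \cite{CTT}, after \cite{Wa,FLPW}. It is the input for the derivation of strong superadditivity in \cite{CF}, and it was proved for the free scalar field in \cite{MTW}. The idea of obtaining it from half-sided modular inclusions is due to \cite[Sect.~6]{CTT}. That paper works at the level of rigour of theoretical physics, and identifies the algebra of the complement of a cut with the commutant. Here duality is a conclusion.
\smallskip

\noindent
{\it The flux and the stress-energy tensor.} Let $d=2$ or $3$. In place of the time-slice axiom, assume that there is a stress-energy tensor $T$ whose two-point function has canonical dimension. We prove that \eqref{intro1} holds again, and that in all local states
\begin{equation}\label{intro2}
d\E(y)=\Big(\int_{-\infty}^{\infty}T_{vv}(0,v,y)\,dv\Big)dy
\end{equation}
(Theorem \ref{main}). In particular, the Averaged Null Energy Condition (ANEC) holds. Both statements can fail if the condition on the dimension is dropped.

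Formula \eqref{intro2} is what turns the abstract convexity theorems into statements on energy, and it is treated as heuristic in \cite{HL,MTW}. Physical derivations of \eqref{intro2} or of the ANEC use path integrals, the replica trick or operator product expansions \cite{FLPW,HKT,CTT}. The ANEC was proved for free fields in \cite{Kl} and for two-dimensional theories in \cite{V}. Our proof uses only axioms on flat spacetime, and no conformal symmetry.
\smallskip

\noindent
{\it Saturation of the QNEC.} Let $S(\g)$ be the relative entropy of a state with respect to the vacuum on $\M_\g$. The local QNEC says that the diagonal part of the second variation of $S$ is non-negative. For the waves in \cite{CLR} this part is $2\pi(\partial_v\Phi)^2$. Leichenauer, Levine and Shahbazi-Moghaddam \cite{LLS} conjectured that it vanishes in interacting theories, so that the entanglement entropy determines the energy density. They verified this in holographic models, and \cite{BCFLS} gives replica arguments for conformal theories with a twist gap.

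We find the exact criterion. The diagonal part is isolated by roughening the cut at random on a small scale, a procedure that needs no differentiability. Its contribution vanishes for all normal states of finite relative entropy if and only if the two-point function of $\E$ gives no mass to the diagonal (Theorem \ref{sat}). In other words, the QNEC is saturated exactly when no single light ray carries a finite fraction of the null momentum.

The diagram shows how the results depend on each other.
\[
\begin{CD}
\boxed{\text{Time-slice axiom}} @>{d\geq2}>> \boxed{\text{Null energy flux}} @<{d=2,3}<< \boxed{\text{Stress-energy tensor}}\\
@. @VV{\text{no atoms}}V @.\\
@. \boxed{\text{QNEC saturation}} @.
\end{CD}
\]

\section{The modular Hamiltonian of a null cut}\label{cuts}

\subsection{Preliminaries}
Let $\A$ be a local net of von Neumann algebras on the double cones of $\R^{d+1}$, acting on a separable Hilbert space $\H$. It is covariant under a positive energy representation $U$ of the connected Poincar\'e group. The vacuum $\Om$ is the only translation invariant vector up to a scalar, and it is cyclic for every $\A(O)$. If $X$ is open, $\A(X)$ is generated by the $\A(O)$ with $\bar O\subset X$. Scalar products are linear in the second variable.

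We set $n=d-1$ and $x=(u,v,y)$, so the metric is $du\,dv-|dy|^2$. The groups $e^{itP}$, $e^{it\bar P}$, $e^{itK}$ implement the flows of $\partial_v$, $\partial_u$ and
\[
\zeta=v\partial_v-u\partial_u\ .
\]
Thus $P,\bar P\geq0$, $i[K,P]=P$ and $i[K,\bar P]=-\bar P$. As is well known, Lorentz covariance gives $\ker P=\mathbb C\Om$.

Let $W=\{u<0<v\}$ and $\M=\A(W)$. Throughout the paper we assume the {\it Bisognano-Wichmann property}: the modular operator and conjugation of $(\M,\Om)$ satisfy
\[
\Delta=e^{-2\pi K},\qquad J\A(O)J=\A(jO),\qquad JU(g)J=U(jgj),
\]
where $j(u,v,y)=(-u,-v,y)$. It holds for nets generated by Wightman fields \cite{BW}.

We use four facts from modular theory; see \cite{L} for standard subspaces. Modular operators are written $\Delta_i=e^{-2\pi K_i}$.
\begin{itemize}
\item[(M1)] \cite{Wi,AZ} Let $\Om$ be cyclic and separating for $\mathcal N_1\subset\mathcal N_2$, with $\Ad e^{itK_2}\mathcal N_1\subset\mathcal N_1$ for $t\geq0$. Then $V(e^t-1)=e^{itK_2}e^{-itK_1}$ extends to a one-parameter unitary group with positive generator. It satisfies $\Ad V(1)\mathcal N_2=\mathcal N_1$, $\Ad e^{itK_2}V(s)=V(e^ts)$ and $J_2V(s)J_2=V(-s)$.
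\item[(M2)] If von Neumann algebras increase to $\mathcal N$, and $\Om$ is cyclic and separating for all of them and for $\mathcal N$, their modular unitaries converge strongly to those of $\mathcal N$. This is monotone convergence of closed forms.
\item[(M3)] If $H_1\subset H_2$ are standard subspaces, then $(\Delta_1+t)^{-1}\leq(\Delta_2+t)^{-1}$ for $t>0$. Hence $K_1\leq K_2$ on $\Dom(K_1)\cap\Dom(K_2)$.
\item[(M4)] A bounded selfadjoint operator mapping a standard subspace into itself commutes with its modular group. Indeed, it commutes with the Tomita operator, hence with its adjoint.
\end{itemize}

If $x=(u,v,y)$ and $u\neq0$, the light cone of $x$ meets the null plane $u=0$ in the graph of
\[
q_x(z)=v-|z-y|^2/u\ ,\qquad z\in\R^n .
\]
For a continuous function $\g:\R^n\to\R$ put
\[
W_\g={\rm int}\{x:u<0,\ q_x\geq\g\}\ ,\qquad W'_\g={\rm int}\{x:u>0,\ q_x\leq\g\}=jW_{-\g}\ .
\]
These are the regions on the two sides of the cut, and they are spacelike separated. We set $\M_\g=\A(W_\g)$. Then $\M_0=\M$, the algebra $\M_\g$ decreases as $\g$ increases, and $\Ad e^{itK}\M_\g=\M_{e^t\g}$.

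The letter $\ell$ always denotes an affine function $\ell(y)=c+b\cdot y$. The Poincar\'e transformations
\[
\Lambda_\ell(u,v,y)=\big(u,\ v+\ell(y)+|b|^2u/4,\ y+bu/2\big)
\]
form an abelian group, fix $\partial_v$, and map $W_\g$ onto $W_{\g+\ell}$. In particular $W_\ell$ is a wedge. We write $U_\ell(s)=U(\Lambda_{s\ell})=e^{isP_\ell}$, so $P_1=P$.

Let $\C$ be the set of continuous functions with $\ell\leq\g\leq C(1+|y|^2)$ for some $\ell$ and $C$. For $\g\in\C$ the vacuum is cyclic and separating for $\M_\g$. We denote by $H_\g$ the closure of $\{A\Om:A=A^*\in\M_\g\}$ and by $e^{-2\pi K_\g}$ the modular operator.

Suppose that $\g_m\searrow\g$ pointwise in $\C$, and that $\g_1\leq\max(\g,C(1+|y|))$. Each $x\in W_\g$ has a compact neighbourhood on which $q_{x'}\geq\g+\e$ for some $\e>0$. Since $q_{x'}$ grows quadratically, Dini's theorem gives $x\in W_{\g_m}$ for large $m$. So, by (M2),
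\begin{equation}\label{cont}
e^{itK_{\g_m}}\to e^{itK_\g}\quad\text{strongly}.
\end{equation}

\subsection{The generator associated with a cut}
\begin{proposition}\label{gen}
For $\g\in\C$ there is a unique one-parameter unitary group $U_\g(s)=e^{isP_\g}$ such that
\begin{equation}\label{defU}
U_\g(e^t-1)=e^{itK}e^{-itK_\g}\ .
\end{equation}
Moreover:
\begin{itemize}
\item[$(a)$] $U_\g(s)$ fixes $\Om$ and commutes with every $U_\ell(r)$. We have $\Ad e^{itK}P_\g=e^tP_\g$ and $JP_\g J=P_\g$.
\item[$(b)$] If $s\geq0$, then $\Ad U_\g(s)\M_\ell=\M_{\ell+s\g}$ and $U_{\ell+s\g}(r)=U_\ell(r)U_\g(sr)$.
\item[$(c)$] If $\g\geq0$, then $P_\g\geq0$. If $\g$ is bounded, then $|P_\g|\leq\|\g\|_\infty P$.
\end{itemize}
\end{proposition}
\begin{proof}
For affine functions, \eqref{defU} is a relation in the Poincar\'e group. If $\ell\leq\g$, the boost $e^{itK_\ell}$ maps $W_\g$ onto $W_{\ell+e^t(\g-\ell)}$. So (M1) applies to $\M_\g\subset\M_\ell$ and gives a group $V_\ell$. If also $\ell'\leq\g$, the defining formulas give
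\begin{equation}\label{VV}
V_\ell(s)=U_{\ell'-\ell}(s)V_{\ell'}(s)\ ,\qquad s>-1\ .
\end{equation}
Compare \eqref{VV} at $-s$ with its inverse at $s$. We see that the two factors on the right commute for $|s|<1$. They then commute at rationally related parameters, hence at all parameters. So $V_\ell$ commutes with $U_{\ell'-\ell}$.

If $\g\geq\ell+|y|-m$ for some $m$, the functions $\ell'-\ell$ so obtained span all affine functions. Thus $V_\ell$ commutes with all the $U(\Lambda_{\ell''})$. The same holds for every $\g\geq\ell$ in $\C$, by \eqref{cont} applied to $\g_m=\max(\g,\ell+|y|-m)$.

Therefore $U_\g(s)=U_\ell(s)V_\ell(s)$ is a group. It satisfies \eqref{defU}, and $(a)$ follows from (M1). For any affine $\ell'$ we have
\[
\Ad U_\g(1)\M_{\ell'}=\Ad\big(U_{\ell'-\ell}(1)U_\ell(1)V_\ell(1)\big)\M_\ell=\Ad U_{\ell'}(1)\M_\g=\M_{\ell'+\g}\ .
\]
Conjugating by boosts gives the first formula in $(b)$. The second follows from the first and \eqref{defU}.

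For $\g\geq0$ we may take $\ell=0$, so $P_\g\geq0$. If $c=\|\g\|_\infty<\infty$, this gives $P_\g+cP\geq0$. The group $V(s)=U_\g(-s)e^{iscP}$ maps $\M$ into $\Ad U_\g(-s)\M_{s\g}=\M$ for $s\geq0$, and $\Ad e^{itK}V(s)=V(e^ts)$. So it is the group that (M1) associates with $\Ad V(1)\M\subset\M$, and $cP-P_\g\geq0$.
\end{proof}
We write $U_\g=U_\g(1)$. By \eqref{defU}, a vector $\Psi\in\Dom(K)$ lies in $\Dom(K_\g)$ iff it lies in $\Dom(P_\g)$, and then
\begin{equation}\label{KP}
K_\g\Psi=K\Psi-P_\g\Psi\ .
\end{equation}
So far nothing says that $P_\g$ is linear in $\g$. Let $C_b$ be the space of bounded continuous real functions on $\R^n$. We say that $\A$ {\it has a null energy flux} if
\begin{equation}\label{add}
U_{\g+\eta}=U_\g U_\eta\ ,\qquad \g,\eta\in C_b\ .
\end{equation}

\subsection{Existence of the null energy flux}
We say that $\A$ has the {\it local time-slice property} if
\[
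\A(O)\subset\A(X_1)\vee\A(X_2)
\]
whenever the open sets $X_1,X_2$ cover the closed base of the double cone $O$. This combines the usual axioms of local primitive causality and additivity. We write $\g\wedge\eta$ and $\g\vee\eta$ for the minimum and the maximum of two functions.

\begin{lemma}\label{lattice}
Assume the local time-slice property. If $\g$ and $\eta$ are Lipschitz, then $\M_{\g\wedge\eta}=\M_\g\vee\M_\eta$.
\end{lemma}
\begin{proof}
Only the inclusion $\subset$ needs a proof. Let $L$ be a common Lipschitz constant. As $r^2/|u|\geq Lr-L^2|u|/4$, we have
\begin{equation}\label{near}
W_\g\cup W_\eta\supset\{u<0,\ v>(\g\wedge\eta)(y)+L^2|u|/4\}\ .
\end{equation}
Let $\bar O\subset W_{\g\wedge\eta}$. Choose $a=(u_a,v_a,y_a)\in W_{\g\wedge\eta}$ with $\bar O$ in the interior of the causal future $J^+(a)$. On the set $\{v\geq q_a(y)\}$, the function
\[
\big(v-(\g\wedge\eta)(y)\big)/(v-v_a+1)
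\]
is continuous, positive, and tends to $1$ at infinity. So it has a lower bound $c>0$.

Let $\Sigma$ be the spacelike hyperplane $u=-\tau(v-v_a+1)$, with $\tau>0$. The points of $\Sigma\cap J^+(a)$ satisfy $u<0$ and $v\geq q_a(y)$. By \eqref{near} they lie in $W_\g\cup W_\eta$ if $\tau L^2<4c$. They form the closed base of a double cone with lower tip $a$, which contains $O$ for small $\tau$. Hence $\A(O)\subset\M_\g\vee\M_\eta$.
\end{proof}

\begin{theorem}\label{TS}
Let $d\geq2$. A net with the local time-slice property has a null energy flux.
\end{theorem}
\begin{proof}
Let $\kappa=\ell_1\vee\dots\vee\ell_m$ and let $\g\in\C$ be Lipschitz. By Lemma \ref{lattice} and Proposition \ref{gen}$(b)$,
\[
\Ad U_{\g+\kappa}\,\M_{-\kappa}=\bigvee_i\Ad U_{\g+\kappa}\,\M_{-\ell_i}=\bigvee_i\M_{\g+\kappa-\ell_i}=\M_\g\ .
\]
The case $\g=0$ reads $\M_{-\kappa}=\Ad U_\kappa^*\M$. So $V=U_\g^*U_{\g+\kappa}U_\kappa^*$ maps $\M$ onto itself and fixes $\Om$. It therefore commutes with $e^{itK}$. But
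\[
\Ad e^{itK}V=U_\g(-e^t)U_{\g+\kappa}(e^t)U_\kappa(-e^t)\to1\qquad(t\to-\infty)\ .
\]
Hence $U_{\g+\kappa}=U_\g U_\kappa$.

Suppose that $\eta\in\C$ is a difference $\kappa_1-\kappa_2$ of two such maxima. Then
\[
U_{\g+\eta}U_{\kappa_2}=U_{\g+\kappa_1}=U_\g U_{\kappa_1}=U_\g U_\eta U_{\kappa_2}\ ,
\]
so $U_{\g+\eta}=U_\g U_\eta$. A finite minimum of such maxima is such a difference, because $\min_i\kappa_i=\sum_i\kappa_i-\max_i\sum_{j\neq i}\kappa_j$. Every function in $C_b$ is a decreasing limit of finite minima of functions $c+L\max_i|y^i-z^i|$ with $L\geq0$. So \eqref{add} follows from \eqref{cont} and \eqref{defU}.
\end{proof}

\begin{corollary}\label{structure}
Let $\A$ have a null energy flux and let $\g,\eta\in C_b$.
\begin{itemize}
\item[$(a)$] The operators $P_\g$ commute strongly. There is a positive measure $\E$ on $\R^n$, with values in the forms on $\Dom(P)$, such that $P_\g=\int\g\,d\E$. In particular $\E(\R^n)=P$.
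\item[$(b)$] $K_\g$ is the closure of $K-\int\g\,d\E$ on $\Dom(K)\cap\Dom(P)$.
\item[$(c)$] $\Ad U_\g\,\M_\eta=\M_{\g+\eta}$ and $\Ad e^{itK_\g}\M_\eta=\M_{\g+e^t(\eta-\g)}$.
\item[$(d)$] {\rm (Haag duality)} $\A(W_\g)'=\A(W'_\g)$.
\item[$(e)$] {\rm (Markov property)} $K_\g+K_\eta=K_{\g\wedge\eta}+K_{\g\vee\eta}$ on $\Dom(K)\cap\Dom(P)$.
\end{itemize}
\end{corollary}
\begin{proof}
By \eqref{add}, $U_\g(s)=U_{s\g}$ for all real $s$, these groups commute, and $P_\g$ is linear in $\g$ on $\Dom(P)$. Let $\Psi\in\Dom(P)$. The functional $\g\mapsto(\Psi,P_\g\Psi)$ is positive. It tends to $0$ along sequences $\g_m\searrow0$, by \eqref{cont} and Proposition \ref{gen}$(c)$. So Daniell's theorem gives $(a)$.

The domain in $(b)$ is dense and invariant under $e^{itK_\g}=U_{(1-e^t)\g}e^{itK}$, so it is a core. Then \eqref{KP} gives $(b)$ and $(e)$. Item $(c)$ follows from $\M_\eta=\Ad U_\eta\M$. Finally,
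\[
\A(W'_\g)=J\M_{-\g}J=JU_\g^*\M U_\g J=U_\g\M'U_\g^*=\M_\g'\ .\qedhere
\]
\end{proof}

\section{The flux and the stress-energy tensor}\label{stress}
In this section $d=2$ or $3$, so $n\leq2$. The time-slice property is not assumed.

The argument starts from $P_\g=i[K,P_\g]$. We replace $K$ by a local integral of $T$ concentrated near the null plane, and we show that $P_\g$ acts on this integral, up to a small error, by shifting each light ray.

\subsection{Assumptions and first estimates}
Let $\D$ be the Fr\'echet space of smooth vectors for $U$, and put $N=1+P+\bar P$. A bounded operator $A$ is {\it smooth} if $g\mapsto\Ad U(g)A$ is smooth in norm. By a {\it stress-energy tensor} we mean a pointlike field of the net, in the sense of \cite{FH}, with the following properties.
\begin{itemize}
\item[(T1)] $T_{ab}(x)$ is a symmetric, conserved, Poincar\'e covariant tensor of Hermitian forms with zero vacuum expectation, and $N^{-m}T_{ab}(0)N^{-m}$ is bounded for some $m$.
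\end{itemize}
Then $T(f)=\int T_{ab}f^{ab}d^{d+1}x$ maps $\D$ continuously into itself for every real test tensor $f$.
\begin{itemize}
\item[(T2)] If $\supp f\subset O$ and $C\in\A(O)'$, then $(T(f)\Phi,C\Psi)=(C^*\Phi,T(f)\Psi)$ for $\Phi,\Psi\in\D$.
\item[(T3)] $T$ generates the boosts: $\int_{x^0=0}[T_{0b}\zeta^b,A]\,d^dx=[K,A]$, as forms on $\D$, for every smooth local $A$.
\end{itemize}
By (T2) and a partition of unity, $T(f)\Om\in H_\g$ if $\supp f\subset W_\g$.

Let $(p,\bar p,k)$ be the spectral variables of $P$, $\bar P$ and the transverse momentum, so $|k|^2\leq4p\bar p$. Let $\mu_{ab}$ be the spectral measure of the generalised vector $T_{ab}(0)\Om$. We say that $T$ has {\it canonical dimension} if
\begin{itemize}
\item[(T4)] $\mu_{ab}\{p+\bar p\leq E\}\leq CE^{2d+2}$ for all $E>0$.
\end{itemize}
This means that $\|T(f(\cdot/\lambda))\Om\|$ is bounded in $\lambda>0$. In a conformal theory it is constant. With a mass gap, only large $E$ matters.

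From now on $T$ satisfies (T1)--(T4), and indices refer to the coordinates $(u,v,y)$. The {\it weight} $w\in[-2,2]$ of a pair $ab$ is the number of indices $v$ minus the number of indices $u$.

\begin{lemma}\label{spec}
$\mu_{ab}\{p\leq\alpha,\ \bar p\leq\beta,\ |k|\leq\kappa\}\leq C(\alpha/\beta)^w(\alpha\beta)^{2+n/2}\kappa^n$ for all $\alpha,\beta,\kappa>0$.
\end{lemma}
\begin{proof}
By boost covariance we may take $\alpha=\beta=E$. Let $\mu$ be the sum of the spectral measures of all Cartesian components. It is rotation invariant, and a fixed boost changes it by a bounded factor. Split the set according to the sign of $p-\bar p$, and apply to the two parts the boosts $(p,\bar p)\mapsto(2^{\pm1}p,2^{\mp1}\bar p)$. We are left with points of energy $p^0=p+\bar p\leq3E$ whose spatial momentum is at least $3p^0/5$. On a sphere of such momenta, the fraction with $|k|\leq\kappa$ is at most $C(\kappa/p^0)^n$. By (T4), $\int_{p^0\leq3E}(\kappa/p^0)^nd\mu\leq C\kappa^nE^{n+4}$.
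\end{proof}

We say that a real test tensor is {\it adapted to $(\delta,V,r)$ at $z$} if
\[
f^{ab}(u,v,y)=(V/\delta)^{w/2}F^{ab}\big(u/\delta,\ v/V,\ (y-z)/r\big)\ ,
\]
where $F$ ranges in a bounded subset of $C_c^\infty$. Constants may depend on this subset, but not on $\delta,V,r,z$. We have
\[
|\hat f^{ab}|\leq C_j(V/\delta)^{w/2}\,\delta Vr^n\,(1+Vp+\delta\bar p+r|k|)^{-j}
\]
for all $j$. So Lemma \ref{spec} gives
\begin{equation}\label{norm}
\|T(f)\Om\|\leq C\,(r^2/\delta V)^{n/4}\ .
\end{equation}
A Poincar\'e generator acts on $T(f)\Om$ by the Lie derivative of $f$. Hence each of the operators
\begin{equation}\label{ops}
iK,\qquad iVP,\qquad i\delta\bar P,\qquad\text{and, if $r^2=\delta V$,}\quad i(V/r)P_{y^j-z^j}
\end{equation}
maps $T(f)\Om$ to a vector $T(f')\Om$, with $f'$ adapted to the same data and $\supp f'\subset\supp f$. For the last one, the Killing field of $P_{y^j-z^j}$ is $(y^j-z^j)\partial_v+\frac u2\partial_j$.

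We call $X\Om$ a {\it local vector} if $X$ and $X^*$ map $\D$ continuously into itself and commute with $T(x)$ for all $x$ spacelike to some double cone. Examples of $X$ are the smooth local observables and the polynomials in compactly smeared, relatively local fields with polynomial energy bounds. The local vectors form a dense, Poincar\'e invariant subspace.

\begin{lemma}\label{decay}
Let $\Psi$ be a local vector and let $y$ range in a compact set. There is a continuous seminorm $|\cdot|_*$ on $\D$ such that
\[
|(\Phi,T_{vv}(0,v,y)\Psi)|\leq|\Phi|_*\,(1+|v|)^{-2}\ ,\qquad\Phi\in\D\ .
\]
Moreover $\int(\Phi,T_{vv}(0,v,y)\Om)\,dv=0$.
\end{lemma}
\begin{proof}
All matrix elements of $T(x)$ between vectors of $\D$ are bounded in $x$, so we only consider large $|v|$.

First let $\Psi=\Om$. We prove the bound locally uniformly in $(u,y)$; by translating $\Phi$ we may take $u=0$, $y=0$. Write $t_\Phi(v)=(\Phi,T_{vv}(0,v,0)\Om)=\int e^{ipv}d\nu_\Phi(p)$. Lemma \ref{spec} gives $\mu_{vv}\{p\leq\alpha,\bar p\leq\beta\}\leq C\alpha^{4+n}\beta^n$. By the Schwarz inequality,
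\[
|\nu_\Phi|([0,\alpha])\leq C\alpha^{2+n/2}\|N^2\Phi\|\ .
\]
Boost covariance gives $(v\partial_v+2)t_\Phi=t_{-iK\Phi}$. So every $(p\partial_p)^j\nu_\Phi$ obeys a bound of the same form. Use a smooth dyadic partition in $p$ and integrate by parts four times. The piece $p\sim\alpha$ contributes at most $|\Phi|_*\alpha^{2+n/2}(1+\alpha|v|)^{-4}$, and the sum is $O(|v|^{-2-n/2})$. The Fourier transform of $t_\Phi$ is then continuous and vanishes on a half-line, so $\int t_\Phi\,dv=0$.

Now let $\Psi=X\Om$ and $t=(\Phi,T_{vv}(x)\Psi)$. We use the commuting vector field method. Consider the functions that are finite sums of matrix elements of components of $T$ between vectors of $\D$, with coefficients polynomial in $(u,y)$. They are bounded when $(u,y)$ is bounded. By covariance under translations and under the Killing fields $\zeta$ and $y^j\partial_u+\frac v2\partial_j$, this class is stable under $v\partial_v$ and $v\partial_j$. The conservation law reads
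\[
\partial_uT_{vb}=-\partial_vT_{ub}+\tfrac12\textstyle\sum_j\partial_jT_{jb}\ .
\]
Applied twice, it expresses $\partial_u^2T_{vv}$ through second derivatives of $T$ in $(v,y)$ only. Hence $|v^2\partial_u^2t|\leq|\Phi|_*$ for bounded $(u,y)$.

Let $X$ be localised in $|u|,|v|<c$. If $u\leq-c$ and $v\geq c$, then $t=(X^*\Phi,T_{vv}(x)\Om)=O(v^{-2})$ by the first part. The bound on $\partial_u^2t$ gives
\[
t|_{u=0}=2t|_{u=-c}-t|_{u=-2c}+O(v^{-2})=O(v^{-2})\ .
\]
For $v\leq-c$ we use $u\geq c$ in the same way.
\end{proof}

\subsection{Two consequences of monotonicity}
We fix a real $\g\in C_c^\infty(\R^n)$; constants may depend on it. Let $\ell_z$ be the affine function tangent to $\g$ at $z$, and $\langle z\rangle=1+|z|$. Since $\g$ has compact support,
\begin{equation}\label{taylor}
|\g(y)-\ell_z(y)|\leq\kappa_z|y-z|^2\ ,\qquad\kappa_z=C\langle z\rangle^{-2}.
\end{equation}

\begin{lemma}\label{moment}
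Let $H_1\subset H_2$ be standard subspaces and $h\in H_1\cap\Dom(\log\Delta_2)$. Then $h\in\Dom(\log\Delta_1)$ and
\[
\|\log\Delta_1\,h\|^2\leq4\|\log\Delta_2\,h\|^2+9\|h\|^2\ .
\]
\end{lemma}
\begin{proof}
Let $F(\lambda)=-\int_0^1(t+\lambda)^{-1}\log t\,dt$. By (M3), $(h,F(\Delta_1)h)\leq(h,F(\Delta_2)h)$. From $F(e^{-s})=\int_0^\infty r(1+e^{r-s})^{-1}dr$ we get $\frac14\max(s,0)^2\leq F(e^{-s})\leq s^2+2$. This controls the spectral part $\Delta_1\leq1$. For the other part, use $(\log\lambda)^2\leq\lambda$ for $\lambda\geq1$, and $\|\Delta_1^{1/2}h\|=\|h\|$.
\end{proof}

The next lemma says that a vector localised near one light ray only sees the tangent of the cut at that ray. Parabolic cuts are also used to bound the transverse spread of a state in the work on scale and conformal invariance reviewed in \cite{Na}.

\begin{lemma}\label{cell}
Let $f$ be adapted to $(\delta,V,r)$ at $z$, with $r^2\leq\delta V$ and $\supp f\subset\{u<0\}$. Then
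\[
\|(P_\g-P_{\ell_z})T(f)\Om\|\leq C\langle z\rangle^{-2}\,\delta\,(r^2/\delta V)^{n/4}\ .
\]
\end{lemma}
\begin{proof}
Suppose that $|u|<c\delta$, $|v|<cV$ and $|y-z|<cr$ on $\supp f$. Put $q(y')=|y'-z|^2/(2c\delta)$. In the part $u<0$ of this box we have $q_x\geq q-2cV$. So
\[
h=e^{2icVP}T(f)\Om\in H_q\ .
\]
By \eqref{norm} and \eqref{ops}, $m=\|h\|+\|Kh\|\leq C(r^2/\delta V)^{n/4}$.

Lemma \ref{moment} for $H_q\subset H_0$, together with \eqref{KP}, gives $h\in\Dom(P_q)$ and $\|P_qh\|\leq Cm$. Let $\tilde H=U_q^*H_0$. Its modular group is $e^{it\tilde K}=U_q(e^t-1)e^{itK}$. Hence $\|\tilde Kh\|=\|Kh+P_qh\|\leq Cm$.

Put $\eta=(\g-\ell_z)/(2c\delta\kappa_z)\in\C$. By \eqref{taylor}, $-q\leq\eta\leq q$. By locality,
\[
\M_q\subset\M_\eta\subset\A(W'_{-q})'=(J\M_qJ)'=\Ad U_q^*\M\ .
\]
Thus $h\in H_\eta\subset\tilde H$, and Lemma \ref{moment} gives $\|K_\eta h\|\leq Cm$. So $\|P_\eta h\|\leq Cm$. Finally, $P_\g-P_{\ell_z}=2c\delta\kappa_zP_\eta$ on $\D$, and this operator commutes with $P$.
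\end{proof}

\begin{lemma}\label{half}
$P_\g$ maps $\D$ into $\Dom(N^{1/2})$.
\end{lemma}
\begin{proof}
Let $L$ be the Lipschitz constant of $\g$ and $e=(-1,L^2/4,0)$. For $u<0$ and $t>0$,
\[
q_{x+te}(z)=\min_{z'}\Big(q_x(z')+\frac{|z-z'|^2}t+\frac{tL^2}4\Big)\geq\min_{z'}\big(q_x(z')+L|z-z'|\big)\ .
\]
So $W_\g+te\subset W_\g$. The generator of this translation is $Z=\frac{L^2}4P-\bar P$. By (M3),
\[
(e^{-itZ}\Psi,K_\g e^{-itZ}\Psi)\leq(\Psi,K_\g\Psi)\ ,\qquad\Psi\in\D,\ t\geq0\ .
\]
Differentiate at $t=0$, using \eqref{KP}. As forms on $\D$, we get $i[\bar P,P_\g]\leq\bar P+\frac{L^2}4P$. Replacing $\Psi$ by $J\Psi$ changes the sign of the left hand side only. Hence $\pm i[N,P_\g]\leq CN$. By polarisation,
\[
|(N\Phi,P_\g\Psi)|\leq\|\Phi\|\,\|P_\g N\Psi\|+C\|N^{1/2}\Phi\|\,\|N^{1/2}\Psi\|\leq C_\Psi\|N^{1/2}\Phi\|
\]
for $\Phi,\Psi\in\D$. As $\D$ is a core for $N$, we conclude that $P_\g\Psi\in\Dom(N^{1/2})$.
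\end{proof}

\subsection{The action of $P_\g$ near the null plane}
We now add up the estimates of Lemma \ref{cell}. Let $|f|_\g$ be the integral of $\sum|f^{ab}|$ over the points with ${\rm dist}(y,\supp\g)\leq2$.

\begin{proposition}\label{geom}
Let $\Psi\in\D$. Let $f$ be adapted to $(\delta,V,1)$ at $z_0$, with $\rho=\sqrt{\delta V}\leq1$ and $\supp f\subset\{u<0\}$. Then
\[
\Big|(T(f)\Om,P_\g\Psi)-\int f^{ab}(x)\,(\Om,T_{ab}(x)P_{\ell_y}\Psi)\,d^{d+1}x\Big|\leq C_\Psi\Big(\frac{\rho^{1/20}}{V\langle z_0\rangle^2}+\rho|f|_\g\Big)\ .
\]
\end{proposition}
\begin{proof}
Use a partition of unity to write $f=\sum_zf_z$, $z\in\rho\mathbb Z^n$. Here $f_z$ is adapted to $(\delta,V,\rho)$ at $z$ and supported in $|y-z|\leq2\rho$. There are at most $C\rho^{-n}$ terms, all with $|z-z_0|\leq C$. The map $y\mapsto\ell_y$ is smooth and vanishes off $\supp\g$. So $\sum_z(T(f_z)\Om,P_{\ell_z}\Psi)$ differs from the integral in the statement by at most $C_\Psi\rho|f|_\g$. It remains to estimate
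\[
Z=\sum_zZ_z\ ,\qquad Z_z=(P_\g-P_{\ell_z})T(f_z)\Om\ .
\]
Put $m=\delta\langle z_0\rangle^{-2}$. As $P_\g$ commutes with every $P_\ell$, Lemma \ref{cell} and \eqref{ops} give
\[
\|VPZ_z\|\leq Cm\ ,\qquad\|VP_{y^j-z^j}Z_z\|\leq C\rho m\ .
\]
Since $P_{y^j-z^j}-P_{y^j-z'^j}=(z'^j-z^j)P$, we have
\[
(z'^j-z^j)(PZ_z,PZ_{z'})=(P_{y^j-z^j}Z_z,PZ_{z'})-(PZ_z,P_{y^j-z'^j}Z_{z'})\ .
\]
So $|(VPZ_z,VPZ_{z'})|\leq Cm^2\min(1,\rho/|z-z'|)$. Bound the minimum by its square root and sum over $z,z'$. This gives
\begin{equation}\label{large}
\|VPZ\|\leq Cm\rho^{-n}\rho^{1/4}\ .
\end{equation}

To treat small values of $P$, take a real $\varphi\in C_c^\infty(\R)$ with integral $1$. For $M\geq1$ put $\Pi=\int\varphi(s)e^{isMVP}ds$. Then $\Pi T(f_z)\Om=T(f'_z)\Om$, where $f_z'$ is a convolution of $f_z$ in $v$. This convolution has width $MV$, and its amplitude is reduced by the factor $M^{-1}\leq M^{w/2}$. So $f'_z$ is adapted to $(\delta,MV,\rho)$, uniformly in $M$. By Lemma \ref{cell}, $\|\Pi Z_z\|\leq CmM^{-n/4}$.

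Since $\|(1-\Pi)Z\|\leq CM\|VPZ\|$, we obtain from \eqref{large}
\[
\|Z\|\leq Cm\rho^{-n}\big(M^{-1/4}+M\rho^{1/4}\big)\ .
\]
Choose $M=\rho^{-1/5}$, and note that $\delta\rho^{-n}\leq\delta\rho^{-2}=V^{-1}$.
\end{proof}

\subsection{Explicit expression for the flux}
For $\Phi\in\D$ and a local vector $\Psi$, Lemma \ref{decay} allows us to define
\[
E_\g(\Phi,\Psi)=\int\g(y)\,(\Phi,T_{vv}(0,v,y)\Psi)\,dv\,dy\ .
\]

\begin{proposition}\label{AB}
Let $A\in\A(O_A)$ and $B\in\A(O_B)$ be smooth and selfadjoint, with $\bar O_A\subset W_0$ and $\bar O_B\subset W_0'$. Then $(B\Om,P_\g A\Om)=E_\g(B\Om,A\Om)$.
\end{proposition}
\begin{proof}
{\it A Leibniz rule.} For small $s\geq0$ put $A_s=\Ad U_\g(s)A$ and $B_s=\Ad U_\g(s)B$. By Proposition \ref{gen}$(b)$, $B_s$ commutes with $A$ and $A_s$ commutes with $B$. With $\Psi=BA\Om$ we get
\[
U_\g(s)\Psi-\Psi=B_s(A_s-A)\Om+A(B_s-B)\Om\ .
\]
Hence
\begin{equation}\label{leibniz}
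iP_\g\Psi=\xi+\xi'\ ,\qquad\xi=iBP_\g A\Om\ ,\quad\xi'=iAP_\g B\Om\ .
\end{equation}
The operator $B$ preserves $\Dom(N)$, hence $\Dom(N^{1/2})$ by interpolation. So $\xi\in\Dom(N^{1/2})$ by Lemma \ref{half}.
\smallskip

\noindent
{\it Local boost generators.} Let $a$ be the lower tip of $O_A$ and $b$ the upper tip of $O_B$. The closed cones $J^+(a)$ and $J^-(b)$ are disjoint. Choose a smooth real function $\theta$ equal to $1$ near $J^+(a)$ and to $0$ near $J^-(b)$. For large Euclidean norm $|x|$, we require $\theta$ to be homogeneous of degree zero, with $\theta=1$ if $x^0\geq|x|/2$ and $\theta=0$ if $x^0\leq-|x|/2$.

For a compactly supported one-form $\alpha$, put $T[\alpha]=\int T_{cd}\zeta^c\alpha^d\,d^{d+1}x$. By conservation this vanishes on differentials of test functions. For a real test function $\chi$ we may thus set
\begin{equation}\label{Q}
Q(\chi)=T[\chi\,d\theta]=-T[\theta\,d\chi]=T[(1-\theta)\,d\chi]\ .
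\end{equation}
Let $g_R(x)=g(x/R)$, where $g$ is a real test function equal to $1$ near $0$. Let $h(u)$ be smooth, with $h=1$ for $u\leq-2$ and $h=0$ for $u\geq-1$. Put
\[
h_\e(u)=h(u/\e)\ ,\qquad\tilde h_\e(u)=h(-u/\e)\ ,\qquad k_\e=1-h_\e-\tilde h_\e\ ,
\]
and $Q=Q(h_\e g_R)$, $\tilde Q=Q(\tilde h_\e g_R)$, for $R$ large and $\e$ small.

We have $[Q,A]=[K,A]$. Indeed, $\chi=h_\e g_R$ equals $1$ near $\bar O_A$. On $\supp d\chi$, the function $\theta$ equals $1$ in the future of $\bar O_A$ and $0$ in its past. The current $[T_{cd}\zeta^d,A]$ is conserved and vanishes at points spacelike to $\bar O_A$. So the claim follows from (T3) and Gauss' theorem, applied above the hyperplane containing the base of $O_A$.

Moreover $Q$ commutes with $B_s$, in the sense of (T2), for small $s\geq0$. Indeed, by the second expression in \eqref{Q}, $Q$ is smeared over a compact subset of $\{u<0\}\setminus J^-(b)$. For $x$ in this set we have $q_x>q_b$. So there is an affine $\ell$ strictly between the convex paraboloid $q_x$ and the concave paraboloid $q_b$. Then $x\in W_\ell$ and $\bar O_B\subset W'_\ell$, so $B_s\in\M_\ell'$ for small $s$ by Proposition \ref{gen}$(b)$. A finite partition of unity gives the claim.

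In the same way, $[\tilde Q,B]=[K,B]$ and $\tilde Q$ commutes with $A_s$, by the third expression in \eqref{Q}. Therefore
\[
2i\,\Im(Q\Om,AB_s\Om)=(B_s\Om,KA\Om)\ ,\qquad 2i\,\Im(\tilde Q\Om,BA_s\Om)=-(KB\Om,A_s\Om)\ .
\]
We differentiate at $s=0$ and subtract. Since $i[K,P_\g]=P_\g$, we get
\[
(B\Om,P_\g A\Om)=2i\,\Im\big((Q\Om,\xi')-(\tilde Q\Om,\xi)\big)\ .
\]
By \eqref{leibniz} and \eqref{Q}, this is the exact identity
\begin{equation}\label{four}
(B\Om,P_\g A\Om)=2i\,\Im(I_1+I_2+I_3+I_4)\ ,
\end{equation}
where
\begin{align*}
I_1&=-(T[\theta g_R\,dh_\e]\Om,\,iP_\g\Psi)\ ,& I_2&=-(T[\theta h_\e\,dg_R]\Om,\,iP_\g\Psi)\ ,\\
I_3&=-(Q(g_R)\Om,\,\xi)\ ,& I_4&=(Q(k_\e g_R)\Om,\,\xi)\ .
\end{align*}
We let first $\e\to0$ and then $R\to\infty$. Note that the components of negative weight of the test tensor $\zeta^{(c}\alpha^{d)}$ contain the factor $\zeta^u=-u$.
\smallskip

\noindent
{\it The term $I_4$.} Fix $R$ and let $f$ be the test tensor of $T[k_\e g_R\,d\theta]$. Its Fourier transform is bounded by $C_j\e^\nu(1+p+\e\bar p+|k|)^{-j}$, with $\nu=1$ if $w\geq0$ and $\nu=2$ if $w<0$. Decompose dyadically in $1+\bar p$. Lemma \ref{spec} gives
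\[
\|N^{-1/2}T(f)\Om\|^2\leq C\sum_w\ \sum_{\beta=1,2,4,\dots}\e^{2\nu}\beta^{1-w+n/2}(1+\e\beta)^{-5}\ .
\]
This is bounded in $\e$, because $1-w+n/2\leq2\nu$. On the other hand, $(T(f)\Om,\Phi)=O(\e)$ for $\Phi\in\D$. As $\D$ is a core for $N^{1/2}$ and $\xi\in\Dom(N^{1/2})$, we get $I_4\to0$ as $\e\to0$.
\smallskip

\noindent
{\it The term $I_3$.} The test tensor of $T[\theta\,dg_R]$ is adapted to $(R,R,R)$. So $Q(g_R)\Om$ is bounded and $\|PQ(g_R)\Om\|\leq C/R$. This vector is orthogonal to $\Om$, and the range of $P$ is dense in $\Om^\perp$. Hence it tends weakly to $0$, and $I_3\to0$ as $R\to\infty$.
\smallskip

\noindent
{\it The term $I_2$.} Write $h_\e=\sum_\delta(h_\delta-h_{2\delta})$, with $\delta=\e,2\e,4\e,\dots$ Let $f_\delta$ be the test tensor of $T[\theta(h_\delta-h_{2\delta})dg_R]$. It vanishes for $\delta>CR$. It is uniformly bounded, supported in $u<0$, and adapted to $(\delta,R,R)$ at $0$. Fix $\sigma\in(0,1)$.

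Let $\Phi$ be the sum of the vectors $T(f_\delta)\Om$ with $\delta R>\sigma$. By \eqref{norm} and \eqref{ops},
\[
\|P^j\Phi\|\leq CR^{-j}(R^2/\sigma)^{n/4}\leq C_\sigma R^{1-j}\ ,\qquad j=1,2\ .
\]
So $\|P_\g\Phi\|\leq C_\sigma$ and $\|PP_\g\Phi\|\leq C_\sigma/R$. As for $I_3$, it follows that $(P_\g\Phi,\Psi)\to0$ as $R\to\infty$, uniformly in $\e$.

If $\delta R\leq\sigma$, cut $f_\delta$ into pieces adapted to $(\delta,R,1)$ at the points $z_0\in\mathbb Z^n$, $|z_0|\leq CR$. We have $\sum\langle z_0\rangle^{-2}\leq C\log R$ and $|f_\delta|_\g\leq C\delta R$. So Proposition \ref{geom} gives
\[
|(T(f_\delta)\Om,P_\g\Psi)|\leq C(\delta R)^{1/40}R^{-1}\log R+C\delta R\ .
\]
The sum over these $\delta$ is at most $C(R^{-1}\log R+\sigma)$. As $\sigma$ is arbitrary, $I_2\to0$ as $R\to\infty$, uniformly in $\e$.
\smallskip

\noindent
{\it The term $I_1$.} Fix $R$. The test tensor $f$ of $-T[\theta g_R\,dh_\e]$ is adapted to $(\e,1,1)$. We have $f^{vv}=-2v\theta g_R\,\partial_uh_\e$, and the other components tend to $0$ in $L^1$. The volume element is $\frac12du\,dv\,dy$. Covariance under $\Lambda_\ell$ gives
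\[
(\Om,T_{vv}(0,v,y)\,iP_{\ell_y}\Psi)=-\g(y)\,\partial_v(\Om,T_{vv}(0,v,y)\Psi)\ .
\]
By Proposition \ref{geom} and an integration by parts,
\[
\lim_{\e\to0}2i\,\Im I_1=\int_{u=0}\g\;\partial_v(v\theta g_R)\;(\Om,[T_{vv},BA]\Om)\,dv\,dy\ .
\]
On $u=0$, the form $[T_{vv},A]$ is supported in $J^+(a)$ and $[T_{vv},B]$ is supported in $J^-(b)$. By the choice of $\theta$, the integral equals
\[
\int_{u=0}\g\;\partial_v(vg_R)\,\big((B\Om,T_{vv}A\Om)-(\Psi,T_{vv}\Om)\big)\,dv\,dy\ .
\]
The functions $\partial_v(vg_R)$ are uniformly bounded and tend to $1$. By Lemma \ref{decay}, the limit as $R\to\infty$ is $E_\g(B\Om,A\Om)$. The proposition now follows from \eqref{four}.
\end{proof}

\begin{theorem}\label{main}
Let $d=2$ or $3$, and let $\A$ have a stress-energy tensor of canonical dimension. Then $\A$ has a null energy flux, so Corollary \ref{structure} applies. For every local vector $\Psi$ and every $\g\in C_b$,
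\begin{equation}\label{formula}
(\Psi,K_\g\Psi)=(\Psi,K\Psi)-\int\g(y)\Big(\int_{-\infty}^\infty(\Psi,T_{vv}(0,v,y)\Psi)\,dv\Big)dy\ .
\end{equation}
Along every complete null line $x+\R e$, the integral $\int e^ae^b(\Psi,T_{ab}(x+se)\Psi)\,ds$ converges absolutely and is non-negative.
\end{theorem}
\begin{proof}
We first show that the vectors $B\Om$ of Proposition \ref{AB} are total in $\D$. Let $\lambda$ be a continuous linear functional vanishing on them, and let $X$ be any smooth local observable. The function $x\mapsto\lambda(U(x)X\Om)$ is polynomially bounded, has spectrum in the forward cone, and vanishes on an open set. So it vanishes identically. The vectors $X\Om$ form a $U$-invariant subspace of $\D$ that is dense in $\H$, hence dense in $\D$ \cite{Po}. So $\lambda=0$. The same holds for the vectors $A\Om$.

Let $\g\in C_c^\infty$. By Lemma \ref{decay}, the form $E_\g(\Phi,\Psi)-(\Phi,P_\g\Psi)$ is continuous in $\Phi\in\D$ for each local $\Psi$. By Proposition \ref{AB} it vanishes for $\Psi=A\Om$ and all $\Phi$. It is Hermitian on local vectors, so it vanishes for $\Phi=A\Om$ and all local $\Psi$. Hence
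\begin{equation}\label{PE}
(\Phi,P_\g\Psi)=E_\g(\Phi,\Psi)\ ,\qquad\Phi\in\D,\ \Psi\text{ local}.
\end{equation}

The local vectors are a core for $P$. So \eqref{PE} shows that $P_\g$ is linear in $\g\in C_c^\infty$ on $\Dom(P)$. We now deduce commutativity. Let $\eta\in C_c^\infty$, $\eta\geq0$. By Proposition \ref{gen}, $P_\eta=YP$, where $Y$ is bounded, selfadjoint, vanishes on $\Om$, and commutes with $P$ and $K$. For $t\geq0$ we have $U_\g^*U_{\g+t\eta}H_0\subset H_0$. Differentiating at $t=0$, Duhamel's formula gives
\[
\bar Y\,iPh\in H_0\quad\text{for }h\in H_0\cap\Dom(P)\ ,\qquad\bar Y=\int_0^1U_\g(-s)YU_\g(s)\,ds\ .
\]
The vectors $iPh$ include $e^{isP}h'-h'$ for all $h'\in H_0$ and $s\geq0$. By the mean ergodic theorem, their closure contains $H_0\cap\Om^\perp$. So $\bar YH_0\subset H_0$, and $\bar Y$ commutes with the boosts by (M4). This means that
\[
\int_0^rU_\g(-s)YU_\g(s)\,ds=r\bar Y\ ,\qquad r>0\ .
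\]
The integrand is therefore constant, and $P_\g$ commutes strongly with $P_\eta$. By linearity we may drop the condition $\eta\geq0$.

Thus \eqref{add} holds on $\R+C_c^\infty$. Every function in $C_b$ is a decreasing limit of such functions, so \eqref{add} holds on $C_b$ by \eqref{cont}. By \eqref{PE}, the positive measure $(\Psi,d\E\,\Psi)$ has the continuous density $\int(\Psi,T_{vv}(0,v,y)\Psi)\,dv$. This proves \eqref{formula}, and shows that the density is non-negative at every point. The last statement follows by Poincar\'e covariance.
\end{proof}

Some condition like (T4) is necessary. For the free massless scalar field with $d=3$, the tensor $T+\square T$ satisfies (T1)--(T3). If $e(y)\not\equiv0$ is the light-ray integral of $T$ in a local state, that of $T+\square T$ is $e-\nabla^2e$. As $e$ is non-negative and integrable, $\nabla^2e$ is positive somewhere. After scaling the state to a small size, $e-\nabla^2e$ takes negative values.

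\section{Entropy and saturation of the QNEC}\label{entropy}
We return to arbitrary $d\geq2$ and assume that $\A$ has a null energy flux. For a unit vector $\Psi$, let $S(\g)$ and $\bar S(\g)$ be Araki's relative entropies of the state $\Psi$ with respect to the vacuum, on $\M_\g$ and on $\M_\g'=\A(W_\g')$. Every normal state of $\M_\g$ is a vector state. We refer to \cite{OP} for the basic properties of relative entropy.

\subsection{Preliminaries on relative entropy}
The first lemma is a dominated convergence theorem in the spirit of \cite{Sh}. Its proof uses a variant of Kosaki's formula \cite{Ko}.

\begin{lemma}\label{dom}
Let $\g_m,\g,\eta\in C_b$, with $\g_m\geq\eta$ and $S(\eta)<\infty$. If $U_{\g_m}^*\Psi\to U_\g^*\Psi$, then $S(\g_m)\to S(\g)$.
\end{lemma}
\begin{proof}
$S(\g)$ is the relative entropy of $U_\g^*\Psi$ on $\M$. So $S(\g)\leq\liminf S(\g_m)$ by lower semicontinuity.

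Let $\Delta'$ be the relative modular operator of the commutant, given by the closure of the form $X\Om\mapsto\|X^*\Psi\|^2$, $X\in\M_\g'$. Then $S(\g)=(\Psi,\log\Delta'\,\Psi)=\int_0^\infty F_t(\g)\,dt/t$, where
\begin{align*}
F_t(\g)+\frac t{1+t}&=\Big(\Psi,\frac{t\Delta'}{1+t\Delta'}\Psi\Big)=\inf_{X\in\M_\g'}\big(\|\Psi-X\Om\|^2+t\|X^*\Psi\|^2\big)\\
&=\inf_{X\in\M'}\big(\|U_\g^*\Psi-X\Om\|^2+t\|X^*U_\g^*\Psi\|^2\big)\ .
\end{align*}
The first infimum shows that $F_t(\g_m)\leq F_t(\eta)$, which is integrable for $dt/t$. The second shows that $\limsup F_t(\g_m)\leq F_t(\g)$. By Fatou's lemma, $\limsup S(\g_m)\leq S(\g)$.
\end{proof}

The second lemma is a form of the sum rule in \cite{CF,HL}. We include the proof because we need it without assuming finiteness.

\begin{lemma}\label{sum}
Let $\Psi\in\D$ be cyclic and separating for $\M_\g$, $\g\in C_b$. Then, in $[0,\infty]$,
\[
S(\g)=\bar S(\g)+2\pi(\Psi,(K-P_\g)\Psi)\ .
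\]
If $\Psi=V\Om$, with $V\in\A(O)$ a smooth unitary and $\bar O\subset W'_0$, then $S(\g)<\infty$ for all $\g\in C_b$.
\end{lemma}
\begin{proof}
Let $c_s\in\M_\g$ and $c'_s\in\M_\g'$ be the Connes cocycles of the vacuum with respect to $\Psi$. They satisfy $c_{-s}c'_s\Psi=e^{2\pi isK_\g}\Psi$, see \cite[Sect.~2]{HL}. So
\[
(\Psi,c_{-s}\Psi)=(c'_s\Psi,\Psi)+\big(c'_s\Psi,(e^{2\pi isK_\g}-1)\Psi\big)\ .
\]
The last term has derivative $2\pi i(\Psi,K_\g\Psi)$ at $s=0$. The other two terms are the characteristic functions of probability measures with integrable negative tails and with means $S(\g)$ and $\bar S(\g)$. Such a function is differentiable at $0$ iff the mean is finite \cite[XVII.2a]{Fe}. This proves the formula.

The vector $V\Om$ is cyclic and separating for every $\M_\g$, since $W_\g$ and $W'_\g$ both contain double cones spacelike to $O$. Let $c=\|\g\|_\infty$. Then $S(c)=0$, so $\bar S(\g)\leq\bar S(c)<\infty$, and so $S(\g)<\infty$.
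\end{proof}

\subsection{The criterion for saturation}
Let $\Psi\in\Dom(P)$. The bilinear form $(P_f\Psi,P_g\Psi)$ is non-negative for $f,g\geq0$, because $P_f$ and $P_g$ are positive and commute. So there is a positive measure $m_\Psi$ on $\R^n\times\R^n$, of mass at most $\|P\Psi\|^2$, with
\[
(P_f\Psi,P_g\Psi)=\int f(y)g(y')\,dm_\Psi(y,y')\ ,\qquad f,g\in C_c(\R^n)\ .
\]
This is the energy-energy correlator on the null plane. We say that the flux {\it has no atoms} if every $m_\Psi$ vanishes on the diagonal $y=y'$.

Fix $\chi\in C_c(\R^n)$ with $\chi\geq0$ and $\sum_{z\in\mathbb Z^n}\chi(\cdot-z)=1$. Let $\e_z=\pm1$ be independent, symmetric random signs. For a real $f\in C_c(\R^n)$ and $\delta>0$, put
\[
f_{\delta,z}(y)=f(y)\chi(y/\delta-z)\ ,\qquad f_\delta=\sum_z\e_zf_{\delta,z}\ .
\]
Thus $\g+f_\delta$ is the cut $\g$ roughened with amplitude $f$ on the transverse scale $\delta$. We define the {\it diagonal second variation} of a functional $G$ by
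\begin{equation}\label{levy}
G''(\g;f)=\lim_{t\to0}\,\lim_{\delta\to0}\ \frac2{t^2\|\chi\|_2^2}\,\big(\mathbb E\,G(\g+tf_\delta)-G(\g)\big)\ ,
\end{equation}
when the limits exist. This is a version of L\'evy's Laplacian. Suppose that $G$ is twice Fr\'echet differentiable in the supremum norm, and that its Hessian is $s(y)\delta(y-y')$ plus a measure vanishing on the diagonal. Then the second order Taylor term gives the value $\int f^2s\,dy$ in \eqref{levy}. So saturation of the local QNEC is the statement $S''=0$. Item $(b)$ below asserts it at finite amplitude, before the limit $t\to0$.

\begin{theorem}\label{sat}
The following are equivalent:
\begin{itemize}
\item[$(a)$] The null energy flux has no atoms.
\item[$(b)$] For all $\g\in C_b$, $f\in C_c(\R^n)$ and all states with $S(\g-|f|)<\infty$,
\[
\lim_{\delta\to0}\mathbb E\,S(\g+f_\delta)=S(\g)\ .
\]
\end{itemize}
\end{theorem}
\begin{proof}
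Write $P_{\delta,z}$ for the generator of $f_{\delta,z}$. For $\Phi\in\Dom(P)$,
\begin{equation}\label{var}
\mathbb E\|P_{f_\delta}\Phi\|^2=\sum_z\|P_{\delta,z}\Phi\|^2=\int f(y)f(y')\sum_z\chi(y/\delta-z)\chi(y'/\delta-z)\,dm_\Phi\ .
\end{equation}
The last sum is at most $1$ and vanishes for $|y-y'|>C\delta$. On the diagonal it is bounded below by a positive constant.

$(a)\Rightarrow(b)$: The quantity \eqref{var} tends to $0$. So $\mathbb E\|U_{f_\delta}^*\Phi-\Phi\|^2\to0$ for $\Phi\in\Dom(P)$, hence for all $\Phi\in\H$. By \eqref{add}, $U_{\g+f_\delta}^*\Psi\to U_\g^*\Psi$ in probability. Since $\g+f_\delta\geq\g-|f|$, Lemma \ref{dom} gives $S(\g+f_\delta)\to S(\g)$ in probability. These random variables are bounded by $S(\g-|f|)$, so $(b)$ holds.

$(b)\Rightarrow(a)$: Let $0\leq f\leq1$, and consider the selfadjoint contractions
\[
\Gamma_\delta=\mathbb E\,U_{f_\delta}=\prod_z\cos P_{\delta,z}\ .
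\]
Let $\Gamma$ be a weak limit point as $\delta\to0$. Take $A=A^*\in\M$ and a smooth $B=B^*\in\A(O)$, $\bar O\subset W_0'$. For real $t$, the state $e^{itB}\Om$ has $S(0)=0$, and $S(-f)<\infty$ by Lemma \ref{sum}. So $\mathbb E\,S(f_\delta)\to0$ by $(b)$. As $U_{f_\delta}AU_{f_\delta}^*\in\M_{f_\delta}$, Pinsker's inequality gives
\[
\varphi_\delta(t)=\mathbb E\,(\Om,e^{-itB}U_{f_\delta}AU_{f_\delta}^*e^{itB}\Om)\to(\Om,A\Om)\ ,\qquad t\in\R\ .
\]
The functions $\varphi_\delta$ are entire and locally uniformly bounded. By Vitali's theorem,
\[
\varphi_\delta'(0)=2\,\Im(B\Om,\Gamma_\delta A\Om)\to0\ .
\]
The vectors $B\Om$ are dense in the symplectic complement of $H_0$. So $\Gamma H_0\subset H_0$, and $\Gamma$ commutes with the boosts by (M4).

The $P_{\delta,z}$ are positive, commute, and have sum at most $P$. Hence
\[
0\leq1-\Gamma_\delta\leq\tfrac12\sum_zP_{\delta,z}^2\leq\tfrac12P^2\ .
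\]
Passing to the limit and boosting, $0\leq1-\Gamma\leq\frac12e^{2t}P^2$ for all real $t$. So $\Gamma=1$, and $\Gamma_\delta\to1$ weakly.

On the spectral subspace $P\leq1$, the inequality $\cos s\leq e^{-s^2/2}$ for $0\leq s\leq1$ gives $1-\Gamma_\delta\geq\frac14\sum_zP_{\delta,z}^2$. So \eqref{var} tends to $0$ for $\Phi$ in this subspace. As $f$ is arbitrary, $m_\Phi$ vanishes on the diagonal. A boost multiplies $m_\Phi$ by a constant, so the same holds for all $\Phi$ with bounded $P$-spectrum. The mass of the diagonal is a quadratic form bounded by $\|P\Phi\|^2$, so it vanishes on $\Dom(P)$.
\end{proof}

For the free scalar field, $m_\Psi$ is concentrated on the diagonal if $\Psi$ is a one-particle vector, by \cite{MTW}. So the flux has atoms, in agreement with the strictly positive second derivative found in \cite{CLR}.

\subsection{Energy density and entanglement}
Assume the hypotheses of Theorem \ref{main}. Let $\Psi$ be a local unit vector with $S(-c)<\infty$ for some $c>0$, and write $t(v,y)=(\Psi,T_{vv}(0,v,y)\Psi)$. Following \cite{Ca}, we define the vacuum subtracted entanglement entropy as the one-sided modular energy minus the relative entropy. We normalise it to vanish at $\g=0$. Thus, for $\g\in C_c(\R^n)$ with $\g>-c$,
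\[
S_{\rm EE}(\g)=2\pi\int\big((v-\g(y))_+-v_+\big)\,t(v,y)\,dv\,dy-S(\g)+S(0)\ .
\]
The integral converges by Lemma \ref{decay}. The quantity $\bar S_{\rm EE}(\g)$ for the complement is defined with $\bar S$ and the weight $(\g(y)-v)_+-(-v)_+$.

\begin{corollary}
If $\Psi$ is cyclic and separating for $\M$ and $\M_\g$, then $S_{\rm EE}(\g)=\bar S_{\rm EE}(\g)$. If the flux has no atoms, then for every $\Psi$ as above and every real $f\in C_c(\R^n)$,
\[
S_{\rm EE}''(\g;f)=2\pi\int f(y)^2\,(\Psi,T_{vv}(0,\g(y),y)\Psi)\,dy\ .
\]
\end{corollary}
\begin{proof}
The two weights differ by $-\g(y)$. By Lemma \ref{sum},
\[
S_{\rm EE}(\g)-\bar S_{\rm EE}(\g)=2\pi(\Psi,P_\g\Psi)-2\pi\int\g\,t\,dv\,dy\ ,
\]
which vanishes by Theorem \ref{main}.

If there are no atoms, $S''(\g;f)=0$ by Theorem \ref{sat}. The first term of $S_{\rm EE}$ has the form $\int\Theta(\g(y),y)\,dy$, with $\partial_v^2\Theta(v,y)=2\pi t(v,y)$. For this term the inner limit in \eqref{levy} exists by periodic averaging. We have $\mathbb Ef_\delta=0$, and $\mathbb Ef_\delta^2\to\|\chi\|_2^2f^2$ weakly. Taylor's formula, whose remainder is uniform in $\delta$, gives the result.
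\end{proof}

\section{Outlook}
Theorems \ref{TS} and \ref{sat} hold for every $d\geq2$. The identification of the flux with the stress-energy tensor is proved only for $d\leq3$. In higher dimensions, Lemma \ref{half} no longer controls the term $I_4$, and the sum over cells in Proposition \ref{geom} needs a better estimate.

We have not proved that the flux has no atoms in any particular interacting model. In a conformal theory with a twist gap, the light-ray operator product expansion predicts an integrable power singularity for the energy-energy correlator, with no contact term \cite{HM,BCFLS}. By Theorem \ref{sat}, a proof of this property would give the saturation conjectured in \cite{LLS} for such theories, in all normal states of finite relative entropy.

\end{document}
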